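\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Distinct zeros in the Selberg class]
{Distinct functions in the Selberg class differ in a positive proportion of their zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that two distinct functions in the Selberg class have different orders of vanishing at no fewer than $cT\log T$ points up to height $T$, for all large $T$, where $c>0$ is an absolute constant. No zero density or orthogonality hypothesis is assumed.
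\end{abstract}

\maketitle


\section{Introduction}

The \emph{Selberg class} consists of the Dirichlet series $F(s)=\sum a(n)n^{-s}$ that have an Euler product, an analytic continuation and a functional equation of Riemann type, and whose coefficients obey the Ramanujan bound \cite{Sel92}. We write $m_F(\rho)$ for the order of $F$ at the point $\rho$. The zeros in the critical strip $0\le\Re\rho\le1$ satisfy
\begin{equation}
\label{eq:rvm}
\sum_{0<\Im\rho\le T} m_F(\rho)=\frac{d_F}{2\pi}\,T\log T+O(T),
\end{equation}
where $d_F$ is the degree of $F$ (see \cite{KP99}).

Distinct primitive functions in this class are expected to have almost no zeros in common. A basic problem in this direction is to show that any two distinct functions $F,G$ differ in a positive proportion of their zeros, that is,
\begin{equation}
\label{eq:problem}
\sum_{0<\Im\rho\le T} |m_F(\rho)-m_G(\rho)|\gg T\log T .
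\end{equation}
This follows from \eqref{eq:rvm} if the degrees are different, so the problem concerns functions of the same degree.

The estimate \eqref{eq:problem} was obtained by Fujii \cite{Fuj74} for Dirichlet $L$-functions. Bombieri and Perelli \cite{BP98} proved it for general $L$-functions under two hypotheses. One is Selberg's orthogonality conjecture for the coefficients. The other is a zero density estimate, which says that $O(T^{1-a(\sigma-1/2)}\log T)$ zeros up to height $T$ have real part greater than $\sigma$, for some $a>0$ and uniformly in $\sigma\ge1/2$. Such an estimate is available in degree one and for certain functions of degree two \cite{Luo95}, but to our knowledge for no primitive function of higher degree.

Without these hypotheses, Murty and Murty \cite{MM94} showed that the symmetric difference of the zero sets up to height $T$ cannot have size $o(T)$. Related results can be found in \cite{BP01}, \cite{Sri02}, \cite{Boo15}. As far as we know, no lower bound of larger order than $T$ has been obtained for the whole class.

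In this paper we prove \eqref{eq:problem} unconditionally. In fact the points may be counted without multiplicities, and the constant does not depend on the functions:

\begin{thm}
\label{thmA}
There is an absolute constant $c>0$ with the following property. Let $F,G$ be distinct functions in the Selberg class. Then for every sufficiently large $T$ there are at least $cT\log T$ distinct points $\rho$ in the critical strip such that $T\le\Im\rho\le2T$ and $m_F(\rho)\ne m_G(\rho)$.
\end{thm}

The order $T\log T$ is best possible, by \eqref{eq:rvm}. The choice $G=1$ shows that every $F\ne1$ in the Selberg class has $\gg T\log T$ distinct zeros up to height $T$. We also obtain the one-sided estimate of \cite{BP98} with both hypotheses removed:

\begin{cor}
\label{corA}
If $F,G$ are distinct functions in the Selberg class and $d_F\ge d_G$, then for all large $T$,
\[
\sum_{0<\Im\rho\le T}\max\{m_F(\rho)-m_G(\rho),\,0\}\gg T\log T .
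\]
\end{cor}

We will prove a more general result, Theorem~\ref{thmB}. It covers short intervals and linear combinations, and it applies to automorphic $L$-functions of any degree, for which the Ramanujan bound is not known.

Our approach comes from the theory of crystalline measures. By the explicit formula, the signed measure with masses $m_F(\rho)-m_G(\rho)$ has a spectrum which, apart from the contribution of the gamma factors, lies on the points $\pm\log n$. We need a lower bound for the density of its support. Lev and Reti \cite[Theorem 3.1]{LR21}, following Kahane and Mandelbrojt \cite{KM58}, obtain such a bound from a \emph{spectral gap}: the gap forces the Cauchy transform to decay, and Jensen's formula then forces it to have many poles. This argument counts each point once, whatever its mass, and it does not need the poles to lie on a line. In Section~\ref{sec:gap} we adapt it to a gap of length about $\log T$ on which the coefficients are small, but need not vanish.

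If there is no such gap, then in Sections \ref{sec:bal} and \ref{sec:rank} we bound the number of points from below by the rank of a matrix. The idea of compressing the explicit formula to a finite matrix, and estimating its rank from traces computed over the primes, is taken from the recent work \cite{Cla26} on the zeta function. Matrix scaling was used for rank bounds in \cite{BDWY11}. This second case is the one that occurs for the classical $L$-functions. The gap theorem and the scaling are what allow us to make no assumption on how much, or how regularly, the coefficients of $F$ and $G$ differ.


\section{Preliminaries}

In this section we define the class of functions that we work with, state the general result, and recall some standard estimates.

\subsection{}
Let $\cL$ be the class of Dirichlet series $F(s)=\sum a(n)n^{-s}$, $a(1)=1$, with the following properties.

\begin{enumerate}
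\item[(i)] The series converges absolutely for $\Re s>1$, and there is a nonzero polynomial $P$ such that $PF$ extends to an entire function of finite order.

\item[(ii)] There are $Q>0$, $\lambda_j>0$, $\mu_j\in\C$ and $|\omega|=1$, such that the function $\Phi(s)=Q^sF(s)\prod_{j=1}^{k}\Gamma(\lambda_js+\mu_j)$ satisfies $\Phi(s)=\omega\,\overline{\Phi(1-\bar s)}$.

\item[(iii)] We have $-F'(s)/F(s)=\sum\Lambda_F(n)n^{-s}$ for $\Re s>1$, where $\Lambda_F$ is supported on the prime powers, and $\Lambda_F(n)=O(n^\theta)$ for some $\theta<1/2$.

\item[(iv)] $\sum_{n\le x}|\Lambda_F(n)|^2=O(x^{1+\eps})$ for every $\eps>0$.
\end{enumerate}

The Selberg class is defined by (i) with $P$ a power of $s-1$, by (ii) with $\Re\mu_j\ge0$, by (iii), and by the Ramanujan bound $a(n)=O(n^\eps)$. The degree is $d_F=2\sum\lambda_j$.

The Selberg class is contained in $\cL$. Indeed, fix $\eps>0$. If $p$ is a large prime, then $|a(p^k)|\le p^{\eps k}$ for all $k\ge1$, so that $|\sum_{k\ge1}a(p^k)z^k|\le1/2$ for $|z|\le p^{-\eps}/3$. Cauchy's estimate for the logarithm of the Euler factor gives $|\Lambda_F(p^k)|\le p^{2\eps k}\log p^k$ for all large $p$. The powers of the finitely many remaining primes contribute $O(x)$ to the sum in (iv), due to (iii).

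The class $\cL$ also contains the standard $L$-function of every unitary cuspidal automorphic representation of $GL_m$ over $\mathbb{Q}$. Here (iii) follows from the known bounds towards the Ramanujan conjecture, and (iv) from Rankin--Selberg theory (see \cite[Section 2 and Appendix]{RS96}).

\subsection{}
Fix $F_1,\dots,F_r\in\cL$ and real numbers $\kappa_1,\dots,\kappa_r$, and put
\[
R(s):=-\sum_{j=1}^r\kappa_j\frac{F_j'(s)}{F_j(s)}=\sum_{n}c(n)n^{-s},
\qquad
m(\rho):=\sum_{j=1}^r\kappa_j\,m_{F_j}(\rho),
\]
where the Dirichlet series represents $R$ for $\Re s>1$. The function $R$ is meromorphic in $\C$. Its poles are the points where $m(\rho)\ne0$. They are simple, with residues $-m(\rho)$. Let
\[
N(T,H):=\#\{\rho:\ m(\rho)\ne0,\ T\le\Im\rho\le T+H\}.
\]

\begin{thm}
\label{thmB}
There is an absolute constant $c>0$ with the following property. If $R$ does not vanish identically, then there are $A$ and $T_0$ such that
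\[
N(T,H)\ge cH\log H
\]
whenever $T\ge T_0$ and $(\log T)^A\le H\le T$.
\end{thm}

From now on we assume that $R\not\equiv0$. The numbers $A$, $T_0$ and all implied constants may depend on the $F_j$ and $\kappa_j$. The constants $c_1,c_2,\dots$ and $C_1,C_2,\dots$ are positive and absolute.

Fix $0\le\theta<1/2$ such that $c(n)=O(n^\theta)$, and denote
\begin{equation}
\label{eq:par}
\eta:=\frac{1/2-\theta}{20},\qquad L:=\frac{\log H}{20}.
\end{equation}
We measure the size of the spectrum by
\[
w:=\sum_n\frac{|c(n)|^2}{n}\,\delta_{\log n},\qquad V(t):=w([0,t]).
\]
It follows from (iv) that
\begin{equation}
\label{eq:subexp}
\log(2+V(t))=o(t),\quad t\to+\infty.
\end{equation}
The proof splits into two cases, according to whether $w([L,2L])$ is smaller or larger than $e^{-\eta L}$.

\subsection{}
The following facts are standard consequences of (i)--(iv), Stirling's formula and the Phragm\'en--Lindel\"of principle (see \cite{KP99} and \cite[Chapter 5]{IK04}).

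For $F\in\cL$ the function $PF$ has at most polynomial growth in every right half-plane. The function $R$ has no poles with $\Re s>1$, and its poles with $\Re s<0$ have bounded imaginary parts. For each fixed $\beta>0$ we have
\begin{equation}
\label{eq:local}
\sum_{\Re\rho\ge-\beta,\ |\Im\rho-\tau|\le1}(1+|m(\rho)|)=O(\log(|\tau|+2)),
\end{equation}
where $\rho$ goes through the poles of $R$, and
\begin{equation}
\label{eq:pf}
R(s)=-\sum_{|\rho-s|\le1}\frac{m(\rho)}{s-\rho}+O(\log(|s|+2)),\quad -\beta\le\Re s\le2 .
\end{equation}
The functional equation gives $\Re(\Phi'/\Phi)=0$ on the critical line. Hence there are real constants $b_0,b_1$ such that, away from the poles,
\begin{equation}
\label{eq:real}
\Re R(\tfrac12+i\tau)=b_1\log\tau+b_0+O(1/\tau),\quad\tau\to+\infty .
\end{equation}

We will use the mean value theorem \cite{MV74}: for any interval $J$,
\begin{equation}
\label{eq:mv}
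\int_J\Big|\sum_{n\le X}z_nn^{-i\tau}\Big|^2d\tau=(|J|+O(X))\sum_{n\le X}|z_n|^2 .
\end{equation}
For higher moments it will be enough to know that if $n,n'$ are distinct positive integers, then
\begin{equation}
\label{eq:offdiag}
\Big|\int_J(n/n')^{i\tau}d\tau\Big|\le\frac{2}{|\log(n/n')|}\le4\min\{n,n'\}.
\end{equation}


\section{Approximate spectral gap and density}
\label{sec:gap}

In this section we treat the case where the spectrum nearly vanishes on $[L,2L]$.

\begin{thm}
\label{thm:gap}
There are $A$ and $T_0$ such that if $T\ge T_0$, $(\log T)^A\le H\le T$ and
\begin{equation}
\label{eq:gap}
w([L,2L])\le e^{-\eta L},
\end{equation}
then $N(T,H)\ge2^{-12}HL$.
\end{thm}

Let $D_X(s):=\sum_{n\le X}c(n)n^{-s}$. The role of the Fourier--Carleman transform in \cite{LR21} will be played by the function $X^{s-1/2}(R(s)-D_X(s))$, $X=e^{2L}$. The gap makes it small slightly to the left of the critical line, while the functional equation prevents it from being small on the line itself.

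\subsection{}
We need Jensen's formula in a half-plane. Let $P_y(\tau):=y/(\pi(y^2+\tau^2))$ be the Poisson kernel.

\begin{lem}
\label{lem:jensen}
Let $f=f_1/f_2$, where $f_1,f_2$ are bounded holomorphic functions in the closed half-plane $\Re s\ge\sigma_1$, neither of them identically zero. Suppose that the poles of $f$ are simple, and that $f(s)$ is bounded as $s\to+\infty$ along the real axis. Then for $y>0$,
\begin{equation}
\label{eq:jensen}
\log|f(\sigma_1+y+i\tau)|\le\int_\R P_y(\tau-v)\log|f(\sigma_1+iv)|\,dv+\sum_\rho G_\rho(\tau),
\end{equation}
where $\rho$ goes through the poles of $f$ with $x_\rho:=\Re\rho-\sigma_1>0$, and
\[
G_\rho(\tau):=\frac12\log\frac{(x_\rho+y)^2+(\tau-\Im\rho)^2}{(x_\rho-y)^2+(\tau-\Im\rho)^2}.
\]
\end{lem}

\begin{proof}
By Nevanlinna's formula \cite[Sections 6.5 and 7.2]{Boa54}, $\log|f_k(\sigma_1+y+i\tau)|$ is equal to the Poisson integral of the boundary values of $\log|f_k|$, minus the sum of $G_\rho(\tau)$ over the zeros of $f_k$, plus $h_ky$. Here $h_k=\limsup_{s\to+\infty}s^{-1}\log|f_k(s)|$. Our assumption gives $h_1\le h_2$. We subtract the two formulas, and discard the nonpositive terms that come from $h_1-h_2$ and from the zeros of $f$.
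\end{proof}

A direct calculation shows that
\begin{equation}
\label{eq:green}
0\le G_\rho(\tau)\le\frac{2x_\rho y}{(\tau-\Im\rho)^2},\qquad
\int_\R G_\rho(\tau)\,d\tau=2\pi\min\{x_\rho,y\}\le2\pi y .
\end{equation}
The last bound does not depend on the position of the pole. This is why no zero density estimate will be needed.

\subsection{}
Next we show that $\Re D_X$ does not stay close to a constant on the critical line.

\begin{lem}
\label{lem:spread}
There is $\delta>0$ such that for all large $X$, every interval $J$ of length at least $X^5$, and every $b\in\R$, the inequality
\[
|\Re D_X(\tfrac12+i\tau)-b|\ge2\delta
\]
holds on a subset of $J$ of measure at least $2^{-9}|J|$.
\end{lem}

\begin{proof}
Consider $Y:=\Re D_X(\frac12+i\tau)$ as a random variable, with $\tau$ uniform in $J$. We compare it with $Z:=\sum_pZ_p$, where
\[
Z_p:=\Re\sum_{k:\ p^k\le X}c(p^k)\,p^{-k/2}z_p^k,
\]
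and the $z_p$ are independent and uniform on the unit circle. The $Z_p$ have mean zero. They are bounded uniformly in $p$ and $X$, since $\theta<1/2$. The variance of $Z$ is $v:=V(\log X)/2$.

Suppose first that $V$ is unbounded, so that $v\to\infty$. We have $\sum_{n\le X}|c(n)|n^{-1/2}\le(2Xv)^{1/2}$. So by \eqref{eq:offdiag} and \eqref{eq:subexp}, the moments of $Y$ and $Z$ of orders up to four differ by $O(X^2(Xv)^2/|J|)=o(1)$. Also $\E Z^4\le3v^2+O(v)$. Hence for large $X$,
\[
\E(Y-b)^2\ge\tfrac12(v+b^2),\qquad \E(Y-b)^4\le8(4v^2+b^4)\le32(v+b^2)^2 .
\]
By the Paley--Zygmund inequality, $(Y-b)^2\ge v/4$ with probability at least $2^{-9}$. So in this case we may take $\delta=1$.

Suppose now that $V$ is bounded. Then $Z$ converges in $L^2$, as $X\to\infty$, to a variable $Z^*=\sum_p Z_p^*$, where $Z_p^*$ is defined as $Z_p$ but with no restriction on $k$. For fixed $X_0$, the Kronecker--Weyl theorem shows that the distribution of $\Re D_{X_0}(\frac12+i\tau)$ tends to that of the corresponding truncation of $Z^*$ as $|J|\to\infty$, wherever $J$ is located. By \eqref{eq:mv}, the mean square of $D_X-D_{X_0}$ on $\frac12+iJ$ is $O(w((\log X_0,\infty)))$, which is small if $X_0$ is large. Hence $Y\to Z^*$ in distribution as $X\to\infty$, for any choice of the intervals $J$.

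Since $R\not\equiv0$, some $Z_p^*$ is a nonconstant real analytic function of $z_p$, and so its distribution has no atoms. By independence the same is true for $Z^*$. Thus the distribution function of $Z^*$ is uniformly continuous, and that of $Y$ converges to it uniformly. So if $\delta$ is small and $X$ is large, then $|Y-b|<2\delta$ has probability at most $1/2$, for every $b$.
\end{proof}

\subsection{}
We now combine the two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $I:=[T,T+H]$, $X:=e^{2L}=H^{1/10}$, and
\[
f(s):=X^{s-1/2}\,(R(s)-D_X(s)).
\]
The poles of $f$ are those of $R$, and $f(s)\to0$ as $s\to+\infty$.

Divide $I$ into intervals of length between $H^{1/2}$ and $2H^{1/2}$. By \eqref{eq:real}, the function $\Re R(\frac12+i\tau)$ is constant up to $o(1)$ on each of them. Hence by Lemma~\ref{lem:spread}, if $T$ is large then there is a set $E\subset I$ such that
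\begin{equation}
\label{eq:lower}
|E|\ge2^{-9}H,\qquad |f(\tfrac12+i\tau)|\ge\delta,\quad\tau\in E .
\end{equation}

Put $y:=\eta/4$ and $\sigma_1:=1/2-y$. Let $P_j$ be the polynomial associated with $F_j$ in (i), and let
\[
f_2(s):=X^{-s}(s+2)^{-q}\prod_{j=1}^rP_j(s)^2F_j(s).
\]
If $q$ is a large integer, then $f_2$ and $f_1:=ff_2$ are bounded and holomorphic in $\Re s\ge\sigma_1$. So Lemma~\ref{lem:jensen} applies to $f$.

On the boundary line we have
\begin{equation}
\label{eq:bdry}
\log|f(\sigma_1+i\tau)|\le-yL+U(\tau),
\end{equation}
where
\[
U(\tau):=\log\big(1+|R(\sigma_1+i\tau)|\big)+\log\big(1+e^{-yL}|D_X(\sigma_1+i\tau)|\big)\ge0 .
\]
Let us show that $U$ is small on average. The gap condition \eqref{eq:gap} gives
\[
\sum_{n\le X}|c(n)|^2n^{-2\sigma_1}=\int_{[0,2L]}e^{2yt}\,dw(t)\le e^{2yL}V(L)+1 .
\]
So by \eqref{eq:mv}, the mean square of $e^{-yL}D_X(\sigma_1+i\tau)$ over any interval of length $H$ is $O(1+V(L))$. By \eqref{eq:local} and \eqref{eq:pf}, the integral of $|R(\sigma_1+iv)|^{1/2}$ over $\tau\le v\le\tau+1$ is $O(\log(|\tau|+2))$. Using the concavity of the logarithm we obtain
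\[
\frac1H\int_{I+jH}U(\tau)\,d\tau\ll\log(2+V(L))+\log\log\big((|j|+2)T\big),\quad j\in\Z .
\]
Since $P_y*\mathbf 1_I=O(1/(1+j^2))$ on $I+jH$, it follows that
\begin{equation}
\label{eq:uavg}
\int_I(P_y*U)(\tau)\,d\tau\ll H\log(2+V(L))+H\log\log T .
\end{equation}

We turn to the poles. All of them have $x_\rho\le1$. By \eqref{eq:green}, a pole with $\Im\rho\in I$ satisfies $\int_IG_\rho\le2\pi y$, while a pole with $\Im\rho$ at distance $d>0$ from $I$ satisfies $\int_IG_\rho\ll\min\{1,\,1/d,\,H/d^2\}$. Together with \eqref{eq:local} this gives
\begin{equation}
\label{eq:poles}
\sum_\rho\int_IG_\rho(\tau)\,d\tau\le2\pi y\,N(T,H)+O(\log^2T).
\end{equation}

Now \eqref{eq:jensen}, \eqref{eq:lower} and \eqref{eq:bdry} imply that
\[
yL+\log\delta\le(P_y*U)(\tau)+\sum_\rho G_\rho(\tau),\quad\tau\in E .
\]
The right hand side is nonnegative on all of $I$. We integrate over $E$, use \eqref{eq:uavg} and \eqref{eq:poles}, and divide by $yHL$. If $A\ge2$, the result is
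\[
2^{-9}\le\frac{2\pi N(T,H)}{HL}+O\Big(\frac{\log(2+V(L))+\log\log T}{L}\Big).
\]
We have $\log\log T\le20L/A$. Together with \eqref{eq:subexp}, this shows that the error term is as small as we wish if $A$ and $T_0$ are large enough. Since $2\pi<8$, the theorem follows.
\end{proof}


\section{Balancing the spectrum}
\label{sec:bal}

If \eqref{eq:gap} fails then $w$ has some mass on $[L,2L]$. This mass may be very unevenly spread, and it may be much smaller than the mass nearby. In this section we construct weights that compensate for this.

Given $t_0\in[L,2L]$ and an integer $M\ge1$, we denote
\begin{equation}
\label{eq:grid}
h:=\frac{L}{8M},\qquad u_j:=\frac{t_0}{2}+\Big(j-\frac{M+1}{2}\Big)h,\quad1\le j\le M,
\end{equation}
and
\[
I_{jk}:=u_j+u_k+[-3h,3h],\qquad I^*_{jk}:=u_j+u_k+[-4h,4h].
\]
Since $(M+3)h\le L/2$, all these intervals are contained in $[L/2,5L/2]$.

\begin{lem}
\label{lem:bal}
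Suppose that $w_0:=w([L,2L])>0$, and let $w_1:=1+V(5L/2)$. Then there are $t_0\in[L,2L]$, an integer $1\le M\le2w_1/w_0$ and positive numbers $x_1,\dots,x_M$, such that
\begin{equation}
\label{eq:bal1}
\sum_{k}x_jx_k\,w(I^*_{jk})\le1\quad\text{for every $j$},
\end{equation}
\begin{equation}
\label{eq:bal2}
\sum_{j,k}x_jx_k\,w(I_{jk})\ge M/16,
\end{equation}
and $x_jx_k\le M^4$ for all $j,k$.
\end{lem}

\begin{proof}
Bisect $[L,2L]$ repeatedly, each time keeping a closed half that carries at least half of the mass. Let $t_0$ be the common point of the intervals obtained. Then for every $M$ which is a power of two,
\begin{equation}
\label{eq:center}
w([t_0-4h,t_0+4h])\ge w_0/(2M).
\end{equation}

For each such $M$ consider the symmetric matrix with positive entries
\[
\alpha_{jk}:=w(I^*_{jk})+M^{-4}.
\]
The function $\frac12\sum\alpha_{jk}x_jx_k-\sum\log x_j$ attains a minimum on $(0,\infty)^M$. At a minimum point we have $\sum_k\alpha_{jk}x_jx_k=1$ for every $j$ (this is the symmetric case of Sinkhorn's theorem \cite{Sin64}). This implies \eqref{eq:bal1} and the bound $x_jx_k\le M^4$. It remains to find $M$ for which \eqref{eq:bal2} holds.

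Let $g(M)$ be the geometric mean of $x_1,\dots,x_M$. Since $u_j+u_{M+1-j}=t_0$, it follows from \eqref{eq:center} that $x_jx_{M+1-j}\le2M/w_0$. Hence
\begin{equation}
\label{eq:gbounds}
g(M)^2\le2M/w_0,\qquad\text{while}\quad g(1)^2\ge1/w_1 .
\end{equation}
If $y_1,\dots,y_M$ are positive numbers with geometric mean $g$, then
\begin{equation}
\label{eq:amgm}
\frac1M\sum_{j,k}\alpha_{jk}y_jy_k=\sum_{j,k}\frac{\alpha_{jk}x_jx_k}{M}\cdot\frac{y_jy_k}{x_jx_k}\ge\frac{g^2}{g(M)^2},
\end{equation}
by the weighted inequality between the arithmetic and geometric means.

Suppose that \eqref{eq:bal2} fails for some $M$. When we pass from $M$ to $2M$, the point $u_j$ is replaced by the two points $u_j\pm h/4$. Give both of them the weight $x_j$. The four intervals $I^*$ of level $2M$ that arise from a pair $(j,k)$ lie within distance $h/2+2h$ of $u_j+u_k$, so they are contained in $I_{jk}$. Hence \eqref{eq:amgm}, applied at level $2M$, gives
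\[
\frac{g(M)^2}{g(2M)^2}\le\frac{4}{2M}\sum_{j,k}x_jx_k\Big(w(I_{jk})+\frac{M^{-4}}{16}\Big)\le\frac2M\Big(\frac M{16}+\frac M{16}\Big)=\frac14 .
\]
So if \eqref{eq:bal2} fails for all the powers of two smaller than $M$, then $g(M)^2\ge M^2g(1)^2$. By \eqref{eq:gbounds} this forces $M\le2w_1/w_0$. Thus there is a first power of two for which \eqref{eq:bal2} holds, and it satisfies the required bound.
\end{proof}


\section{Density in the absence of a gap}
\label{sec:rank}

In this section we treat the remaining case, and then deduce the main results.

\begin{thm}
\label{thm:nogap}
There is $T_0$ such that if $T\ge T_0$, $\log T\le H\le T$ and $w([L,2L])\ge e^{-\eta L}$, then $N(T,H)\ge c_1HL$.
\end{thm}

We take $t_0$, $M$ and $x_j$ from Lemma~\ref{lem:bal}, and $h$, $u_j$ from \eqref{eq:grid}. By \eqref{eq:subexp}, if $T$ is large then
\begin{equation}
\label{eq:msize}
M\le e^{2\eta L}\le H^{1/400},\qquad H^{-1/2}\le h\le L .
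\end{equation}
For a matrix $B$ we denote by $\|B\|_q$ the $\ell^q$ norm of its singular values. Thus $\|B\|_2$ is the Hilbert--Schmidt norm, and $\|B\|_4^4=\tr(BB^*BB^*)$.

\subsection{}
Fix once and for all a smooth function $\psi$, positive on $(-2,2)$ and vanishing elsewhere. For real $\xi$ let
\[
\varphi_{j,\xi}(u):=h^{-1/2}\,\psi\Big(\frac{u-u_j}{h}\Big)e^{-i\xi u}.
\]
Let $K:=\lfloor hH/4\rfloor$, so that
\begin{equation}
\label{eq:size}
HL/64\le KM\le HL/32 .
\end{equation}
For $\tau\in J:=[T+H/4,\,T+H/2]$ put $\xi_a:=\tau+a/h$, $0\le a<K$. These frequencies lie in $[T+H/4,\,T+3H/4]$. Let $W(\tau)$ be the $KM\times KM$ matrix whose entry at row $(a,j)$ and column $(b,k)$ is
\begin{equation}
\label{eq:wdef}
\sqrt{x_jx_k}\;\sum_n\frac{c(n)}{\sqrt n}\,(\varphi_{j,\xi_a}*\varphi_{k,\xi_b})(\log n).
\end{equation}

\begin{lem}
\label{lem:rank}
If $T$ is large, then for every $\tau\in J$ there is a matrix $W_0(\tau)$ of rank at most $N(T,H)$, such that $\|W(\tau)-W_0(\tau)\|_2\le1$.
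\end{lem}

\begin{proof}
For a smooth function $\varphi$ of compact support, let $\widetilde\varphi(s):=\int\varphi(u)e^{u(s-1/2)}du$. By Fourier inversion,
\[
\sum_n\frac{c(n)}{\sqrt n}\,\varphi(\log n)=\frac1{2\pi i}\int_{\Re s=2}R(s)\widetilde\varphi(s)\,ds .
\]
Fix $\beta\in[500,501]$ such that $R$ has no poles on the line $\Re s=-\beta$. The estimates \eqref{eq:local} and \eqref{eq:pf} allow us to move the contour to this line. We obtain
\begin{equation}
\label{eq:explicit}
\sum_n\frac{c(n)}{\sqrt n}\,\varphi(\log n)=-\sum_{\Re\rho>-\beta}m(\rho)\widetilde\varphi(\rho)+\frac1{2\pi i}\int_{\Re s=-\beta}R(s)\widetilde\varphi(s)\,ds .
\end{equation}

Take $\varphi:=\varphi_{j,\xi_a}*\varphi_{k,\xi_b}$, so that $\widetilde\varphi=\widetilde\varphi_{j,\xi_a}\cdot\widetilde\varphi_{k,\xi_b}$. For every fixed $q$ we have $\int\psi(v)e^{vz}dv\ll e^{2|\Re z|}(1+|z|)^{-q}$. Since $I^*_{jk}\subset[L/2,5L/2]$, it follows that
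\[
|\widetilde\varphi(\sigma+iv)|\ll h\,\max\big\{e^{(\sigma-1/2)L/2},\,e^{5(\sigma-1/2)L/2}\big\}\,(1+h|v-\xi_a|)^{-q}.
\]
On the line $\Re s=-\beta$ we have $R(s)=O(\log|s|)$. So the integral in \eqref{eq:explicit} is $O(e^{-250L}\log T)=O(H^{-10})$.

If $\rho$ is a pole with $\Im\rho\notin[T,T+H]$, then $d:=|\Im\rho-\xi_a|\ge H/4$, and so $hd\ge\sqrt d/2$ by \eqref{eq:msize}. Hence $|\widetilde\varphi(\rho)|\ll Hd^{-q/2}$. If we take $q=30$ and use \eqref{eq:local}, we see that these poles together contribute $O(H^{-10})$ to \eqref{eq:explicit}.

Thus the entry \eqref{eq:wdef} is equal to
\[
-\sum_{T\le\Im\rho\le T+H}m(\rho)\cdot\sqrt{x_j}\,\widetilde\varphi_{j,\xi_a}(\rho)\cdot\sqrt{x_k}\,\widetilde\varphi_{k,\xi_b}(\rho)+O(M^2H^{-10}).
\]
Each pole in this sum contributes a matrix of rank at most one. By \eqref{eq:msize} and \eqref{eq:size}, the matrix of the errors has Hilbert--Schmidt norm $o(1)$.
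\end{proof}

\subsection{}
Next we estimate the singular values of $W(\tau)$. We use $\E$ to denote the average over $\tau\in J$.

\begin{lem}
\label{lem:moments}
If $T$ is large, then
\[
\E\|W(\tau)\|_2^2\ge c_2KM,\qquad\E\|W(\tau)\|_4^4\le C_1KM .
\]
\end{lem}

\begin{proof}
For $\nu\in\Z$ let $\Psi_\nu(x):=\int\psi(v)\psi(x-v)e^{-i\nu v}dv$. This function vanishes outside $[-4,4]$, and
\begin{equation}
\label{eq:psi}
|\Psi_\nu(x)|\le\eps_\nu:=\frac{C_2}{1+\nu^2},\qquad\Psi_0(x)\ge c_3\quad\text{for }|x|\le3 .
\end{equation}
If $\nu=a-b$, then a change of variable gives
\[
(\varphi_{j,\xi_a}*\varphi_{k,\xi_b})(t)=e^{-i\nu u_j/h}\,e^{-i\xi_bt}\,\Psi_\nu\Big(\frac{t-u_j-u_k}{h}\Big).
\]
So the $M\times M$ block of $W(\tau)$ at position $(a,b)$ is the product of a diagonal unitary matrix and the matrix $S_\nu(\xi_b)$, where
\[
S_\nu(\xi):=\sum_nn^{-i\xi}B_{\nu,n},\qquad
B_{\nu,n}(j,k):=\sqrt{x_jx_k}\;\frac{c(n)}{\sqrt n}\,\Psi_\nu\Big(\frac{\log n-u_j-u_k}{h}\Big).
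\]
Only prime powers $n$ with $e^{L/2}\le n\le e^{5L/2}=H^{1/8}$ occur in this sum. For each $b$, the frequency $\xi_b$ goes through an interval of length $H/4$.

We apply \eqref{eq:mv} to each entry of $S_0$, and use \eqref{eq:psi} and \eqref{eq:bal2}. This gives
\[
\E\|S_0(\xi_b)\|_2^2\ge\frac12\sum_n\|B_{0,n}\|_2^2\ge\frac{c_3^2M}{32}.
\]
Summing over the $K$ diagonal blocks, we obtain the first assertion.

For the second assertion we fix $\nu$ and write $B_n:=B_{\nu,n}$. The matrix $\sum_nB_nB_n^*$ is positive semidefinite. By \eqref{eq:bal1} its diagonal entries, and hence all its entries, are at most $\eps_\nu^2$ in modulus. Its entry at $(j,j')$ vanishes if $|j-j'|>8$, because then $I^*_{jk}$ and $I^*_{j'k}$ are disjoint for every $k$. The same statements hold for $\sum_nB_n^*B_n$, since each $B_n$ is symmetric. Hence
\begin{equation}
\label{eq:square}
\sum_n\|B_n\|_2^2\le\eps_\nu^2M,\qquad
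\Big\|\sum_nB_nB_n^*\Big\|_2^2+\Big\|\sum_nB_n^*B_n\Big\|_2^2\le34\,\eps_\nu^4M .
\end{equation}
Moreover, the bound $x_jx_k\le M^4$, together with \eqref{eq:par} and \eqref{eq:msize}, gives
\begin{equation}
\label{eq:single}
\|B_n\|_2\ll\eps_\nu M^3e^{-(1/2-\theta)L/2}\le\eps_\nu e^{-4\eta L}.
\end{equation}

Now we expand
\[
\|S_\nu(\xi)\|_4^4=\sum_{n_1,n_2,n_3,n_4}\Big(\frac{n_2n_4}{n_1n_3}\Big)^{i\xi}\tr(B_{n_1}B_{n_2}^*B_{n_3}B_{n_4}^*),
\]
and take the average at $\xi=\xi_b$. Each trace is bounded in modulus by the product of the four Hilbert--Schmidt norms. By \eqref{eq:offdiag}, the terms with $n_1n_3\ne n_2n_4$ contribute
\[
\ll H^{-3/4}\Big(\sum_n\|B_n\|_2\Big)^4\le H^{-1/2}\Big(\sum_n\|B_n\|_2^2\Big)^2\le H^{-1/2}\eps_\nu^4M^2=o(\eps_\nu^4M).
\]

Suppose that $n_1n_3=n_2n_4$. Then either the four numbers are powers of the same prime, or else $\{n_1,n_3\}=\{n_2,n_4\}$. At most $4L$ powers of each prime occur. So by \eqref{eq:square} and \eqref{eq:single}, the terms of the first kind contribute at most
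\[
\sum_p\Big(\sum_k\|B_{p^k}\|_2\Big)^4\le(4L)^3\max_n\|B_n\|_2^2\,\sum_n\|B_n\|_2^2=o(\eps_\nu^4M).
\]
A term of the second kind has the form $\tr(B_nB_n^*B_{n'}B_{n'}^*)$ or $\tr(B_n^*B_nB_{n'}^*B_{n'})$. These traces are nonnegative, and by \eqref{eq:square} their sum over all $n,n'$ is at most $34\eps_\nu^4M$. All the estimates are uniform in $\nu$ and $b$. So for large $T$ we have
\begin{equation}
\label{eq:fourth}
\E\|S_\nu(\xi_b)\|_4^4\le35\,\eps_\nu^4M .
\end{equation}

Finally, let $W_\nu(\tau)$ be obtained from $W(\tau)$ by keeping only the blocks with $a-b=\nu$. There are at most $K$ such blocks, and they occupy disjoint sets of rows and of columns. Hence \eqref{eq:fourth} gives $\E\|W_\nu(\tau)\|_4^4\le35\eps_\nu^4KM$. By the triangle inequality,
\[
\big(\E\|W(\tau)\|_4^4\big)^{1/4}\le(35KM)^{1/4}\sum_{\nu\in\Z}\eps_\nu,
\]
which proves the second assertion.
\end{proof}

\subsection{}
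We can now finish the proofs.

\begin{proof}[Proof of Theorem \ref{thm:nogap}]
Let $N:=N(T,H)$, and let $s_1\ge s_2\ge\dots$ be the singular values of $W(\tau)$. The sum $\sum_{l>N}s_l^2$ is the square of the Hilbert--Schmidt distance from $W(\tau)$ to the matrices of rank at most $N$. By Lemma~\ref{lem:rank} it does not exceed $1$. So the Cauchy--Schwarz inequality gives
\[
\|W(\tau)\|_2^2\le1+N^{1/2}\,\|W(\tau)\|_4^2 .
\]
We average over $\tau$ and use Lemma~\ref{lem:moments}, which yields
\[
c_2KM\le1+(C_1NKM)^{1/2}.
\]
In view of \eqref{eq:size}, this implies that $N\ge c_1HL$ for large $T$.
\end{proof}

Theorem~\ref{thmB} follows from Theorems \ref{thm:gap} and \ref{thm:nogap}.

To obtain Theorem~\ref{thmA} we take $R=G'/G-F'/F$ and $H=T$. This function does not vanish identically, since $F\ne G$ and both series have $a(1)=1$.

Corollary~\ref{corA} follows from the identity $2\max\{m,0\}=|m|+m$, applied to $m=m_F(\rho)-m_G(\rho)$. Indeed, the sum of $|m|$ up to height $T$ is $\gg T\log T$ by Theorem~\ref{thmA}, while the sum of $m$ is at least $-O(T)$ by \eqref{eq:rvm}.


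\section{Remarks}

\subsection{}
The condition $\theta<1/2$ in (iii) cannot be relaxed to $\theta\le1/2$. The function $F(s)=1-2^{1-2s}$ satisfies (i), (iv), and (ii) with $Q=2$, $\omega=-1$ and no gamma factors. It satisfies (iii) with $\theta=1/2$. But it has only $O(T)$ zeros up to height $T$.

\subsection{}
By Brauer's theorem, an Artin $L$-function is a product of integer powers of Hecke $L$-functions, and the latter belong to $\cL$. So Theorem~\ref{thmB} shows that two distinct Artin $L$-functions have different orders at $\gg T\log T$ points up to height $T$. Artin's holomorphy conjecture is not needed for this. In particular, if the Dedekind zeta functions of two number fields have the same order at all but $o(T\log T)$ points up to height $T$, then they coincide.

\subsection{}
Corollary~\ref{corA} does not extend as stated to the case $d_F<d_G$, since $F$ may divide $G$. Our argument does not distinguish between the two signs of $m(\rho)$, and it leaves the following question unanswered:

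\emph{Let $F,G$ be distinct cuspidal automorphic $L$-functions over $\mathbb{Q}$, with $d_F<d_G$. Does $G/F$ have $\gg T\log T$ poles up to height $T$?}


\end{document}
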